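\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\UU}{\mathrm{U}}
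\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}

\begin{document}

\title{A Gross--Kohnen--Zagier theorem for diagonal cycles of CM forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Three weight two forms with complex multiplication by the same field give a Gross--Kudla--Schoen cycle on the cube of a CM elliptic curve. We fix the product $\Psi$ of the three Hecke characters and let the forms and the Shimura curve vary. We prove that the resulting cycles span at most a line in the Griffiths group, and that they are all algebraically trivial when $\Psi$ has root number $+1$. This establishes, for diagonal cycles, the upper bound on the rank predicted by Bloch's conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $K\subset\C$ be an imaginary quadratic field, with quadratic character $\varepsilon_K$ and complex conjugation $c$, and let $E=\C/\mathcal{O}_K$. Write $\Griff$ for the group of homologically trivial one-cycles on $E^3$ modulo algebraic equivalence, tensored with $\C$. Hecke characters of $K$ are taken to be unitary. Such a character has \emph{type} $j$ if its archimedean component is $(z/|z|)^j$, and it is \emph{self-dual} if its restriction to $\A^\times=\A_\Q^\times$ is $\varepsilon_K$.

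Let $\Psi$ be self-dual of type $3$, with root number $\epsilon(\Psi)=\pm1$. Its motive is a twist of a piece of $h^3(E^3)$. Bloch's conjecture \cite{Blo84,Blo85} predicts that the corresponding part of $\Griff$ has dimension $\ord_{s=1/2}L(s,\Psi)$. To our knowledge, this dimension is not known to be finite for a single $\Psi$.

\medskip
Shimura curves supply an infinite family of cycles on which to test the conjecture. Let $B$ be an indefinite quaternion algebra over $\Q$, possibly split, and let $X_U$ be its compactified complex Shimura curve of level $U$. For a character $\psi$ of type $1$, let
\[
\pi_B(\psi)\subset\varinjlim_U H^0(X_U,\Omega^1)
\]
be the Jacquet--Langlands transfer of the weight two theta series of $\psi$, or zero if there is no transfer. Choose a factorization $\Psi=\psi_1\psi_2\psi_3$ into characters of type $1$, and forms $f_i\in\pi_B(\psi_i)$. Each $f_i$ defines a correspondence from $X_U$ to $E$ with complex coefficients. The modified diagonal of \cite{GK92,GS95} in $X_U^3$ therefore gives a class
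\[
\Delta(f_1,f_2,f_3)\in\Griff
\]
(see Definition \ref{def:Delta}). Setting $\Psi_i=\Psi\psi_i^c/\psi_i$, the triple product $L$-function factors as
\begin{equation}\label{eq:fact}
L(s,f_1\times f_2\times f_3)=L(s,\Psi)\,L(s,\Psi_1)\,L(s,\Psi_2)\,L(s,\Psi_3).
\end{equation}
There are infinitely many factorizations of $\Psi$. They give cycles in different Hecke components, on curves of unbounded genus. Nevertheless, Bloch's conjecture requires all these cycles to be proportional if $L(s,\Psi)$ has a simple zero, and to vanish if $L(1/2,\Psi)\neq0$.

\subsection{Main results}
We prove both predictions, with no hypothesis on $K$ or on conductors. Let $\cM(\Psi)\subset\Griff$ be the span of the classes $\Delta(f_1,f_2,f_3)$, for all $B$, all factorizations of $\Psi$ and all $f_i\in\pi_B(\psi_i)$.

\begin{theorem}\label{thm:main}
Let $\Psi$ be a self-dual Hecke character of $K$ of type $3$.
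\begin{enumerate}[(i)]
\item The space $\cM(\Psi)$ has dimension at most one.
\item If $\epsilon(\Psi)=+1$, then $\cM(\Psi)=0$.
\item If $L(1/2,\Psi_i)=0$ for some $i$, then $\Delta(f_1,f_2,f_3)=0$.
\end{enumerate}
\end{theorem}

The following is immediate from the theorem and \eqref{eq:fact}.

\begin{corollary}\label{cor:main}
For every $\Psi$ as above,
\[
\dim\cM(\Psi)\leq\ord_{s=1/2}L(s,\Psi).
\]
If $L(s,f_1\times f_2\times f_3)$ vanishes to order at least $2$ at $s=1/2$, and $L(s,\Psi)$ to order at most $2$, then $\Delta(f_1,f_2,f_3)=0$.
\end{corollary}

The second assertion is predicted by the Gross--Kudla height formula combined with the conjectural non-degeneracy of the height pairing. Our proof uses neither heights nor Abel--Jacobi maps.

\medskip
Each $f_i$ is a sum of theta lifts from Hermitian lines $W_i$, and so $\Delta$ leads to a linear map on a Weil representation of $\UU(W)$, where $W=W_1\oplus W_2\oplus W_3$. This map is visibly invariant under the rational points of the diagonal torus. The main step, Theorem \ref{thm:inv}, is that it is invariant under all of $\UU(W)(\Q)$.

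To prove this, we embed the Shimura curve in a three-dimensional ball quotient and write its class as a sum of products of two divisors. An identity among divisors on powers of $E$ lets us exchange two of the forms $f_i$ with one-forms hidden in these divisors. After the exchange, the invariance follows from the modularity of Kudla's generating series in codimension two.

Sections \ref{sec:symbols} and \ref{sec:ball} set up the cycles and the theta one-forms, and Section \ref{sec:change} proves the invariance. In Section \ref{sec:U3} we study the resulting $\Griff$-valued automorphic forms on $\UU(W)$ and compare different quaternion algebras. Section \ref{sec:proof} deduces Theorem \ref{thm:main}.

\subsection{Relation with earlier work and further questions}
Part (i) is an analogue of the theorem of Gross--Kohnen--Zagier \cite{GKZ87} that Heegner points of varying discriminant are collinear. Bloch \cite{Blo84} proved that the Ceresa cycle of the Fermat quartic $X_0(64)$ has infinite order modulo algebraic equivalence. By Lemma \ref{lem:ceresa}, the bound in (i) is therefore attained for some character of $\Q(i)$. Further evidence for Bloch's conjecture on triple products of elliptic curves is given in \cite{BST97}.

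Vanishing theorems for diagonal and Ceresa cycles are due to Beauville--Schoen \cite{BS23}, Qiu--Zhang \cite{QZ23} and Laga--Shnidman \cite{LS24}. They rest on automorphisms of the curve or on the absence of an invariant trilinear form. Parts (ii) and (iii) need no such condition. The $p$-adic Abel--Jacobi images of diagonal cycles with CM factors are studied by Castella--Do \cite{CD23}, who use them to bound Selmer groups. Such bounds do not give relations among the cycles themselves, since the Abel--Jacobi map is not known to be injective.

Products of theta one-forms are related to special cycles in \cite{KM90,BMM16,Liu21}. Two orthogonal decompositions of a Hermitian plane are compared, at the level of differential forms, in \cite{OAI26}; we use no result of that paper. The modularity theorem that we need is due to Xia \cite{Xia22} for norm-Euclidean $K$. In general it is proved in the preprint \cite{Rau26} of Raum, and the required convergence was obtained independently by Pollack \cite{Pol26}.

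\medskip
We do not show that $\cM(\Psi)$ is non-zero when $L(s,\Psi)$ has a simple zero, nor that it then exhausts the $\Psi$-part of $\Griff$. We also leave open the analogue of Theorem \ref{thm:main} for rational equivalence.

\section{Cycles on the cube of a CM elliptic curve}\label{sec:symbols}
For a smooth projective complex variety $Y$, let $A^*(Y)$ be the ring of cycles modulo algebraic equivalence, with complex coefficients. Recall that $A^1(Y)$ injects into $H^2(Y,\C)$.

Let $H_E(Y)\subset H^0(Y,\Omega^1)$ be the complex span of the forms $\alpha^*dz$, for morphisms $\alpha:Y\to E$. Every $(1,1)$-class on a power of $E$ is a complex linear combination of divisor classes. Hence, for $a,b\in H_E(Y)$, there is a unique element
\[
\ell(a,\bar b)\in A^1(Y)
\]
with cohomology class $[a\wedge\bar b]$. It is bilinear in $(a,\bar b)$ and compatible with pull-back. The following identity is standard.

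\begin{lemma}\label{lem:exchange}
For $a,a',b,b'\in H_E(Y)$ we have, in $A^2(Y)$,
\[
\ell(a,\bar b)\,\ell(a',\bar b')=-\ell(a',\bar b)\,\ell(a,\bar b').
\]
\end{lemma}
\begin{proof}
If $a=\alpha^*dz$, then $\ell(a,\bar a)$ is pulled back from a curve, so its square is zero. Such forms constitute an $\mathcal{O}_K$-module spanning $H_E(Y)$. The pairs $(a,\bar a)$ are therefore Zariski dense in $H_E(Y)\times\overline{H_E(Y)}$, and $\ell(a,\bar b)^2=0$ for all $a,b$. Now polarize in both variables.
\end{proof}

For a one-cycle $Z$ on $Y$ and $a_1,a_2,a_3\in H_E(Y)$, define the \emph{symbol}
\[
\{a_1,a_2,a_3\}_Z=\mathrm{pr}_*\Big((Z\times E^3)\cdot\prod_{i=1}^3\ell(a_i,d\bar z_i)\Big)\in A^2(E^3),
\]
where $\mathrm{pr}:Y\times E^3\to E^3$ is the projection. It lies in $\Griff$, because a three-form restricts to zero on a curve. It is trilinear, and it is alternating by Lemma \ref{lem:exchange}. For a morphism $u:Y'\to Y$, the projection formula gives
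\begin{equation}\label{eq:proj}
\{a_1,a_2,a_3\}_{u_*Z}=\{u^*a_1,u^*a_2,u^*a_3\}_Z.
\end{equation}

It is classical that the forms of level $U$ in $\pi_B(\psi)$ lie in $H_E(X_U)$; this also follows from Lemma \ref{lem:CMtheta} below.

\begin{defi}\label{def:Delta}
For $f_i\in\pi_B(\psi_i)$ and $U$ small enough, set
\[
\Delta(f_1,f_2,f_3)=\vol(X_U)^{-1}\{f_1,f_2,f_3\}_{X_U},
\]
where $\vol$ is the hyperbolic volume. By \eqref{eq:proj} this is independent of $U$.
\end{defi}

Up to the volume factor, this is the image of the small diagonal of $X_U^3$ under the product of the correspondences $\ell(f_i,d\bar z)$. The correction terms in the modified diagonal have a constant coordinate, so they map to zero. The next lemma relates symbols to Ceresa cycles. It is not needed for the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:ceresa}
There is a constant $\kappa\neq0$ such that, for every smooth projective connected curve $C$ and every morphism $\alpha:C\to E^3$, with $a_i=\alpha^*dz_i$,
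\[
\alpha_*C-[-1]_*\alpha_*C=\kappa\{a_1,a_2,a_3\}_C+\overline{\kappa\{a_1,a_2,a_3\}_C}.
\]
\end{lemma}
\begin{proof}
The graph of $\alpha$ is a fixed non-zero multiple of $\prod_i\ell(a_i-dz_i,\bar a_i-d\bar z_i)$. In the expansion of this product, the terms that change sign under $[-1]$ are those with an odd number of forms from $C$. A term with exactly one such form has zero push-forward. Suppose a term has at least three, including some $a_i$ and some $\bar a_j$. By Lemma \ref{lem:exchange} it can be rearranged to contain the factor $\ell(a_i,\bar a_j)$. This factor is a multiple of a fibre $\{x\}\times E^3$, on which the remaining forms from $C$ vanish. Only $\prod_i\ell(a_i,d\bar z_i)$ and its conjugate are left.
\end{proof}

\section{Ball quotients and their one-forms}\label{sec:ball}
All Hermitian spaces are over $K$ and non-degenerate. We refer to \cite{Kud94,HKS96} for Weil representations, and to \cite{Kaz77,BMM16} for theta one-forms.

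\subsection{Weil representations}
Fix a non-trivial character of $\A/\Q$, a non-zero $\delta\in K$ of trace zero, and a self-dual Hecke character $\mu$ of type $\pm1$. The sign of $\delta$ and the type of $\mu$ will be specified below. These data attach a Weil representation to the unitary group of any Hermitian space. Restricting that of $\UU(V\otimes_KW)$ gives a representation
\[
\omega_{V,W}=\cF_{V,W}\otimes\cS_{V,W}
\]
of $\UU(V)(\A)\times\UU(W)(\A)$, with archimedean part $\cF_{V,W}$ and finite part $\cS_{V,W}$. It carries the theta distribution $\theta$, which is invariant under rational points. An orthogonal decomposition of $V$ or of $W$ decomposes $(\omega_{V,W},\theta)$ as a tensor product.

\begin{nota}
We write $\sim$ for equality of linear maps up to a non-zero scalar. The tensor decompositions of the finite parts $\cS_{V,W}$ are canonical up to $\sim$, and this is all that we shall use.

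An automorphic representation of a unitary group has \emph{parameter} $\bigoplus_j\rho_j[n_j]$ if, at almost all primes, its standard base change has the Satake parameters of the representation induced from the characters $\rho_j\circ\det$ of $\mathrm{GL}_{n_j}(\A_K)$. We omit $[1]$. For a character $\chi$ of $\UU(1)(\A)$ we put $\tilde\chi(t)=\chi(t/\bar t)$.
\end{nota}

Let $d=\dim V\leq e=\dim W$. The unramified theta correspondence sends a parameter $\Pi$ for $\UU(V)$ to the parameter
\begin{equation}\label{eq:unram}
(\Pi\otimes\mu^{d-e})\oplus\mu^d[e-d]
\end{equation}
for $\UU(W)$. The roles of $V$ and $W$ can of course be interchanged.

\subsection{Theta one-forms}
Let $V$ have signature $(n,1)$, and let $\BB_V$ be the ball of negative lines in $V\otimes_K\C$. Fix a point of $\BB_V$, with stabilizer $\UU(n)\times\UU(1)$ and complexified tangent space $\mathfrak p^+\oplus\mathfrak p^-$. For a positive line $L$, the Fock model of $\cF_{V,L}$ is $\C[u_1,\dots,u_n,v]$. We choose the sign of $\delta$ so that $\mathfrak p^+$ acts by multiplication by the $u_jv$, and $\mathfrak p^-$ by the operators $\partial_{u_j}\partial_v$.

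We then choose the type of $\mu$ so that the Gaussian in $\cF_{V',W}$ is invariant under $\UU(V'\otimes W)(\R)$ whenever $V'$ and $W$ are positive definite. For such spaces put
\[
\vartheta(\phi)=\theta(\text{Gaussian}\otimes\phi),\qquad\phi\in\cS_{V',W}.
\]
This linear form is non-zero. With our choices, and a suitable coordinate $t$ on the circle, $\UU(1)(\R)$ acts on Fock polynomials of degree $k$ by $t^k$ for a positive line, and by $t^{-k-1}$ for a negative line.

It follows that the span of $u_1,\dots,u_n$ is isomorphic to $\mathfrak p^+$ under $\UU(n)\times\UU(1)$. It is killed by $\mathfrak p^-$, so it defines a closed holomorphic $\UU(V)(\R)$-equivariant one-form $\varphi_L$ on $\BB_V$, with values in $\cF_{V,L}$. For a negative line $L$, complex conjugation gives an antiholomorphic $\SU(V)(\R)$-equivariant form $\varphi_L$. In both cases we set
\[
\eta(\phi)=\theta(\varphi_L\otimes\phi),\qquad\phi\in\cS_{V,L}.
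\]
For positive $L$, two properties follow from the construction.
\begin{enumerate}[label=(T\arabic*)]
\item We have $\gamma^*\eta(\gamma\phi)=\eta(\phi)$ for $\gamma\in\UU(V)(\Q)$. In particular $\eta$ is invariant under $\UU(L)(\Q)$, which acts as the centre.
\item If $V=V_0\oplus V'$ with $V'$ positive definite, then $\eta(\phi\otimes\phi')$ restricts on $\BB_{V_0}$ to $\vartheta(\phi')\eta(\phi)$.
\end{enumerate}

For a neat congruence subgroup $\Gamma\subset\SU(V)(\Q)$, let $Y_\Gamma=\Gamma\backslash\BB_V$, and let $\overline Y_\Gamma$ be its smooth toroidal compactification. The boundary is a disjoint union of abelian varieties of dimension $n-1$ with negative normal bundles. If $n\geq2$, holomorphic one-forms on $Y_\Gamma$ extend to $\overline Y_\Gamma$ \cite{Pom85}. Moreover, the Albanese variety of $\overline Y_\Gamma$ is isogenous to a power of $E$, because its factors are attached to Hecke characters of $K$ (\cite{MR92}, \cite[Theorem 1.1]{Liu21}). Thus, for positive $L$ and small $\Gamma$, we have $\eta(\phi)\in H_E(\overline Y_\Gamma)$. By (T2) this also holds for $n=1$.

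\subsection{Symbols on ball quotients}
Let $A^*(Y_\Gamma)$ be the quotient of $A^*(\overline Y_\Gamma)$ by the ideal of cycles supported on the boundary, and put $A^*(V)=\varinjlim_\Gamma A^*(Y_\Gamma)$. The group $A^1(Y_\Gamma)$ injects into $H^2(Y_\Gamma,\C)$.

Assume that $n\leq3$. Three holomorphic one-forms on a boundary component are then linearly dependent. Since the symbol is alternating, it vanishes on one-cycles in the boundary. Hence
\[
\langle Z;a_1,a_2,a_3\rangle=\vol(Y_\Gamma)^{-1}\{a_1,a_2,a_3\}_Z\in\Griff
\]
is well defined for $Z\in A^{n-1}(V)$. It is independent of $\Gamma$ and invariant under the simultaneous action of $\UU(V)(\Q)$ on the cycle and the forms.

\begin{defi}
Let $W$ be positive definite of dimension $3$, and let $\bw$ be an orthogonal decomposition $W=W_1\oplus W_2\oplus W_3$ into lines. Define a linear map on $\cS_{V,W}=\bigotimes_i\cS_{V,W_i}$ by
\[
\langle Z;\phi_1\otimes\phi_2\otimes\phi_3\rangle_\bw=\langle Z;\eta(\phi_1),\eta(\phi_2),\eta(\phi_3)\rangle.
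\]
For $V_0$ of signature $(1,1)$, with fundamental class $1\in A^0(V_0)$, put
\[
\Delta_{V_0,\bw}=\langle1;\,\cdot\,\rangle_\bw:\cS_{V_0,W}\longrightarrow\Griff.
\]
\end{defi}

A decomposition $V=V_0\oplus V'$, with $V_0$ of signature $(1,1)$, defines a \emph{special curve} $C_\Gamma\in A^{n-1}(Y_\Gamma)$, the image of $(\Gamma\cap\SU(V_0))\backslash\BB_{V_0}$. If $\Gamma$ fixes $\phi\otimes\phi'\in\cS_{V_0,W}\otimes\cS_{V',W}$, then
\begin{equation}\label{eq:restrict}
\langle C_\Gamma;\phi\otimes\phi'\rangle_\bw=c_\bw\,\frac{\vol(C_\Gamma)}{\vol(Y_\Gamma)}\,\vartheta(\phi')\,\Delta_{V_0,\bw}(\phi),
\end{equation}
where $c_\bw\neq0$ depends only on the tensor decompositions. For a small enough normal subgroup $\Gamma'\subset\Gamma$, this follows from (T2) and \eqref{eq:proj}. It then follows for $\Gamma$, because the pull-back of $C_\Gamma$ is a sum of $\Gamma$-translates of $C_{\Gamma'}$.

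\section{Changing the orthogonal decomposition}\label{sec:change}
Our aim here is to show that $\Delta_{V_0,\bw}$ is essentially independent of $\bw$. Throughout the section, $V$ has signature $(3,1)$.

\subsection{Generating series of special cycles}
Let $\HH$ be the split Hermitian plane, and let $r\in\{1,2\}$. We realize $\cS_{V,\HH^r}$ as the Schwartz space of $V(\A_f)^r$. For $\Phi$ in this space, fixed by $\Gamma$, and a Hermitian matrix $T$, Kudla's weighted cycle is
\[
Z(T,\Phi)=\sum_x\Phi(x)Z(x)\in A^r(Y_\Gamma).
\]
The sum runs over the $\Gamma$-orbits of $x\in V^r$ with Gram matrix $T$ and positive definite span. The class $Z(x)$ is the image of the ball orthogonal to $x$, multiplied by the power of the Chern class of the dual tautological bundle that gives it codimension $r$.

Every special curve is of the form $Z(T,\Phi)$ with $r=2$. Indeed, let $x$ be a basis of $V'$ and write $\Gamma=\SU(V)(\Q)\cap U$. Choose $\Phi$ to agree, on adelic pairs with the Gram matrix of $x$, with the characteristic function of $Ux$. By Witt's theorem and strong approximation for $\SU(V_0)$, only the orbit $\Gamma x$ contributes.

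\begin{theorem}\label{thm:kudla}
Let $r\in\{1,2\}$.
\begin{enumerate}[(i)]
\item For fixed $\Phi$, the classes $Z(T,\Phi)$ span a finite-dimensional space and are the Fourier coefficients of a holomorphic Hermitian modular form of weight $4$. The associated function $Z_r(g,\Phi)$ on $\UU(\HH^r)(\R)$ transforms on the right by a character of the standard maximal compact subgroup, and
\[
Z_r(\gamma g,\gamma\Phi)=Z_r(g,\Phi)\qquad\text{for }\gamma\in\UU(\HH^r)(\Q).
\]
\item We have $Z_2((g_1,g_2),\Phi_1\otimes\Phi_2)=Z_1(g_1,\Phi_1)\cdot Z_1(g_2,\Phi_2)$.
\item Let $L$ and $M$ be the positive and negative lines of $\HH\otimes\R$ fixed by the standard maximal compact subgroup. Up to a non-zero constant, $Z_1(g,\Phi)$ has cohomology class $[\theta(g(\varphi_L\wedge\varphi_M)\otimes\Phi)]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (i) and (ii) hold in the Chow ring of $Y_\Gamma$. Part (i) is \cite[Theorem 3.5]{Liu11}, whose convergence hypothesis is supplied by \cite[Theorem A]{Rau26}. Part (ii) is the usual product formula, obtained by excess intersection; see \cite[Theorem 1.1]{YZZ09} and \cite[Section 3]{Liu11}. Part (iii) is the theorem of Kudla--Millson \cite{KM90}, whose Schwartz form is a multiple of $\varphi_L\wedge\varphi_M$ \cite{BMM16}.
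\end{proof}

\subsection{Products of two divisors}
A \emph{frame} $\bv=(L_1,L_2;M_1,M_2)$ is an orthogonal decomposition of $\HH^2$ into positive lines $L_i$ and negative lines $M_i$, all defined over $K$. Its \emph{planes} are $P_i=L_i\oplus M_i$; they may be anisotropic. Define $\Lambda_\bv:\cS_{V,\HH^2}\to A^2(V)$ by
\[
\Lambda_\bv(\phi_1\otimes\phi_2\otimes\phi_1^-\otimes\phi_2^-)=\ell\big(\eta(\phi_1),\eta(\phi_1^-)\big)\cdot\ell\big(\eta(\phi_2),\eta(\phi_2^-)\big),
\]
where $\phi_i\in\cS_{V,L_i}$ and $\phi_i^-\in\cS_{V,M_i}$. Choose $g_\bv\in\UU(\HH^2)(\R)$ carrying the standard positive plane to $(L_1\oplus L_2)\otimes\R$. Up to $\sim$, the map $Z_2(g_\bv,\cdot)$ depends only on $L_1\oplus L_2$.

\begin{proposition}\label{prop:frames}
For every frame $\bv$ we have $\Lambda_\bv\sim Z_2(g_\bv,\cdot)$.
\end{proposition}
\begin{proof}
Call $\bv$ \emph{good} if the assertion holds for it.

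\emph{Step 1: a frame with split planes is good.} By Theorem \ref{thm:kudla}(i) and transport of structure, $\UU(\HH^2)(\Q)$ preserves goodness. We may thus assume that $P_1$ and $P_2$ are the two copies of $\HH$. The assertion then follows from parts (ii) and (iii) of that theorem.

\emph{Step 2: goodness depends only on $(P_1,P_2)$.} Let $\bv$ be good, and put $H=\UU(P_1)\times\UU(P_2)$. For $\Phi_i\in\cS_{V,P_i}$ fixed by $\Gamma$, and $h=(h_1,h_2)\in H(\R)$, consider
\[
D_i(h_i,\Phi_i)=\big[\theta\big(h_i(\varphi_{L_i}\wedge\varphi_{M_i})\otimes\Phi_i\big)\big]\in H^2(Y_\Gamma,\C).
\]
This class is continuous in $h_i$. For rational $h_i$ it equals $D_i(1,h_i^{-1}\Phi_i)$, which lies in $A^1(Y_\Gamma)$. Since $H(\Q)$ is dense in $H(\R)$, it lies in $A^1(Y_\Gamma)$ for all $h_i$.

By assumption there is a constant $\kappa\neq0$ such that
\[
D_1(h_1,\Phi_1)\cdot D_2(h_2,\Phi_2)=\kappa\,Z_2(hg_\bv,\Phi_1\otimes\Phi_2)
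\]
for $h=1$ and all $\Phi_1,\Phi_2$. By Theorem \ref{thm:kudla}(i), the identity extends to $h\in H(\Q)$. For fixed $\Phi_i$, both sides are continuous functions of $h$ with values in a finite-dimensional space. Hence it holds for all $h\in H(\R)$. Any other frame with the same planes becomes equal to $h\bv$ over $\R$ for some $h\in H(\R)$, and the identity for this $h$ says that it is good.

\emph{Step 3: every frame is good.} By Lemma \ref{lem:exchange}, interchanging $L_1$ and $L_2$ does not change $\Lambda_\bv$ up to $\sim$, so it preserves goodness. The plane $P_2$ is an indefinite quadratic space of dimension $4$ over $\Q$, so it represents every non-zero rational number. By Step 2 we may therefore assume that $L_2\cong-M_1$. Now interchange $L_1$ and $L_2$. The first plane of the new frame is $L_2\oplus M_1$, which is split. The second is split by Witt cancellation, and Step 1 applies.
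\end{proof}

\begin{corollary}\label{cor:frames}
\begin{enumerate}[(i)]
\item If $L_1\oplus L_2=L_1'\oplus L_2'$, then $\Lambda_\bv\sim\Lambda_{\bv'}$.
\item The image of $\Lambda_\bv$ contains every special curve.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) is immediate. For (ii), the image contains $Z_2(\gamma g_\bv,\Phi)$ for all rational $\gamma$. By density it contains $Z_2(g,\Phi)$ for all $g$, and hence all the Fourier coefficients $Z(T,\Phi)$.
\end{proof}

\subsection{Invariance under the unitary group}

\begin{theorem}\label{thm:inv}
Let $V_0$ have signature $(1,1)$ and let $W$ be positive definite of dimension $3$. Then $\Delta_{V_0,\bw}\sim\Delta_{V_0,\bw'}$ for any two decompositions $\bw,\bw'$ of $W$, and these maps are invariant under $\UU(W)(\Q)$.
\end{theorem}
\begin{proof}
Put $V=V_0\oplus V'$ with $V'$ a positive definite plane.

Suppose first that $W_3=W_3'$, and let $Q=W_3^\perp$. Identify $Q\oplus(-Q)$ with $\HH^2$, and consider the frames
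\[
\bv=(W_1,W_2;-W_1,-W_2),\qquad\bv'=(W_1',W_2';-W_1,-W_2).
\]
Let $C$ be a special curve. By Corollary \ref{cor:frames}(ii), we can write
\[
C=\sum_j\ell\big(a_j,\eta(\phi^-_{1j})\big)\cdot\ell\big(b_j,\eta(\phi^-_{2j})\big),
\]
with holomorphic one-forms $a_j,b_j$ and with $\phi^-_{ij}\in\cS_{V,-W_i}$.

Take $\phi=\phi_1\otimes\phi_2\in\cS_{V,Q}$ and $\phi_3\in\cS_{V,W_3}$, and insert this expression for $C$ in the definition of $\langle C;\phi\otimes\phi_3\rangle_\bw$. Each term is the push-forward of a product of five divisors on $\overline Y_\Gamma\times E^3$. Apply Lemma \ref{lem:exchange} twice, exchanging $a_j$ with $\eta(\phi_1)$ and $b_j$ with $\eta(\phi_2)$. This gives
\[
\langle C;\phi\otimes\phi_3\rangle_\bw=\sum_j\big\langle\Lambda_\bv(\phi\otimes\phi^-_{1j}\otimes\phi^-_{2j});\,a_j,b_j,\eta(\phi_3)\big\rangle.
\]
By linearity this holds for all $\phi\in\cS_{V,Q}$. The same computation, with the same expression for $C$, gives the same formula with $(\bw',\bv')$ in place of $(\bw,\bv)$. By Corollary \ref{cor:frames}(i), it follows that $\langle C;\cdot\rangle_\bw\sim\langle C;\cdot\rangle_{\bw'}$, with a scalar independent of $C$. Since $\vartheta\neq0$, formula \eqref{eq:restrict} gives $\Delta_{V_0,\bw}\sim\Delta_{V_0,\bw'}$.

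In general, choose a line $L$ orthogonal to both $W_3$ and $W_3'$. In the chain of decompositions
\[
(W_1,W_2,W_3),\quad(L,*,W_3),\quad(L,*,W_3'),\quad(W_1',W_2',W_3'),
\]
consecutive members share a line. Reordering the lines is harmless, because the symbol is alternating. This proves the first assertion.

By (T1), $\Delta_{V_0,\bw'}$ is invariant under $\UU(W_1')(\Q)$. Hence $\Delta_{V_0,\bw}$ is invariant under $\UU(L)(\Q)$ for every line $L\subset W$. These quasi-reflections generate $\UU(W)(\Q)$, by the Cartan--Dieudonn\'e theorem.
\end{proof}

\section{Automorphic forms on the definite unitary group}\label{sec:U3}
Fix $W$ and $\bw$ as in Theorem \ref{thm:inv}, and drop $\bw$ from the notation. For a group $H$ with $H(\R)$ compact, write $[H]=H(\Q)\backslash H(\A_f)$, with its invariant probability measure. Put $G=\UU(W)$, and let $\cA$ be the space of locally constant functions on $[G]$. It is a semisimple representation of $G(\A_f)$.

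\subsection{Results on theta lifts}
We shall use the following known facts.

\begin{theorem}\label{thm:facts}
\begin{enumerate}[(a)]
\item Let $\sigma\subset\cA$ be irreducible with parameter $\rho[2]\oplus\rho'$, where $\rho$ is self-dual and $\rho'$ is trivial on $\A^\times$. Then $\sigma$ has multiplicity one in $\cA$. At a non-split prime, $\sigma_p$ is either non-tempered or supercuspidal. If it is supercuspidal at exactly $m$ primes, then $\epsilon(\rho/\rho')=(-1)^{m+1}$.
\item Let $V$ have dimension $d\in\{2,3\}$, and let $\tau$ be an irreducible space of cusp forms on $\UU(V)$ with parameter $\mu[d-1]\oplus\rho'$. Then, for some line $L$, the space $\tau$ is not orthogonal to all theta series from $\omega_{V,L}$.
\item Let $L,L'$ be positive lines and $\xi$ a character of $[\UU(1)]$. If $\int_{[\UU(1)]}\vartheta(t\phi)\xi(t)^{-1}dt\neq0$ for some $\phi\in\cS_{L,L'}$, then $L(1/2,\tilde\xi\mu^{-1})\neq0$.
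\item At a non-split prime $p$, an irreducible representation of $G(\Q_p)$ has a non-zero theta lift to exactly one of the two Hermitian spaces of dimension $3$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) is Rogawski's description of the non-tempered packets \cite[Chapters 13 and 14]{Rog90}, with the multiplicity formula of \cite{Rog92}; the extra sign comes from the compact real place. In (b), the partial $L$-function of $\tau\otimes\mu^{-1}$ has a pole at $s=d/2$, and this implies the assertion; see \cite[Appendix B]{Liu21} or \cite{Yam14}. Part (c) is the Rallis inner product formula for $\UU(1)\times\UU(1)$ \cite{Rog92,Yan97}. Part (d) is theta dichotomy \cite{HKS96,SZ15}.
\end{proof}

\subsection{A fixed Shimura curve}
Let $V_0$ have signature $(1,1)$. By (T1) and strong approximation, the function $g\mapsto\Delta_{V_0}(g\phi)$ on $\UU(V_0)(\A_f)$ factors through the determinant to a locally constant function on $[\UU(1)]$. For a character $\chi$ of $[\UU(1)]$, put
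\[
\Delta_{V_0,\chi}(\phi)=\int_{[\UU(1)]}\Delta_{V_0}(g\phi)\,\chi(\det g)^{-1}\,d(\det g).
\]
Then $\Delta_{V_0}(\phi)$ is the finite sum of the $\Delta_{V_0,\chi}(\phi)$.

\begin{proposition}\label{prop:line}
Suppose that $\Delta_{V_0,\chi}\neq0$.
\begin{enumerate}[(i)]
\item There are a class $z\in\Griff$, an irreducible $\sigma\subset\cA$ with parameter $\tilde\chi\mu^{-1}[2]\oplus\mu^2$, and a surjection $\phi\mapsto F_\phi$ onto $\sigma$, such that
\[
\Delta_{V_0,\chi}(h\phi)=F_\phi(h)\,z\qquad\text{for }h\in G(\A_f).
\]
\item We have $\epsilon(\mu^3\tilde\chi^{-1})=-1$.
\item There is a positive line $V'$ such that each function $\overline{F_\phi}\cdot(\chi\circ\det)$ has the form $h\mapsto\vartheta(h\phi')$, with $\phi'\in\cS_{V',W}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $\lambda$ be a linear form on $\Griff$. By Theorem \ref{thm:inv}, the function $h\mapsto\lambda(\Delta_{V_0,\chi}(h\phi))$ lies in $\cA$. We obtain a $G(\A_f)$-equivariant map $\cS_{V_0,W}\to\cA$ that transforms by $\chi\circ\det$ under $\UU(V_0)(\A_f)$. Since $\cA$ is semisimple, Howe duality \cite{GT16} shows that this map factors through one fixed irreducible quotient $\sigma$, the theta lift of $\chi\circ\det$. Its parameter is given by \eqref{eq:unram}. By multiplicity one in Theorem \ref{thm:facts}(a), the maps obtained from different $\lambda$ are proportional. This proves (i).

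(ii) We claim that, at a non-split prime $p$, the representation $\sigma_p$ is supercuspidal if and only if $V_{0,p}$ is anisotropic. Recall from \cite[Chapter 3]{MVW87} that the first non-zero lift of a supercuspidal representation in a Witt tower is supercuspidal, and that the supercuspidal supports of the later lifts are explicit.

Suppose that $V_{0,p}$ is isotropic and $\sigma_p$ is supercuspidal. As $\sigma_p$ is not a character, it does not lift to the zero space. Its lift $\chi_p\circ\det$ to the non-compact group $\UU(V_{0,p})$ is then supercuspidal, which is absurd.

Suppose that $V_{0,p}$ is anisotropic, so that $\chi_p\circ\det$ is supercuspidal. If it had a non-zero lift to the line in the Witt tower of $W_p$, then $\sigma_p$ would be a constituent of a unitary principal series. It would be tempered and not supercuspidal, contrary to Theorem \ref{thm:facts}(a). So $\sigma_p$ is the first lift and is supercuspidal. This proves the claim.

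Since $V_0$ is isotropic over $\R$, it is anisotropic at an even number of primes. Theorem \ref{thm:facts}(a) gives $\epsilon(\tilde\chi\mu^{-3})=-1$. A self-dual character and its inverse have the same $L$-function, so (ii) follows.

(iii) The representation $\bar\sigma\otimes(\chi\circ\det)$ has parameter $\mu[2]\oplus\tilde\chi\mu^{-2}$. By Theorem \ref{thm:facts}(b), it pairs non-trivially with a theta series attached to a line $V'$. We may take the archimedean vector to be $G(\R)$-invariant. The action of the centre shows that there is no such vector if $V'$ is negative, and only the Gaussian if $V'$ is positive. So the functions $\vartheta(h\phi')$ form a subrepresentation of $\cA$ that is not orthogonal to $\bar\sigma\otimes(\chi\circ\det)$. By multiplicity one, it contains this representation.
\end{proof}

\subsection{Varying the Shimura curve}

\begin{proposition}\label{prop:link}
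For fixed $W$ and $\chi$, all the non-zero maps $\Delta_{V_0,\chi}$ have the same image.
\end{proposition}
\begin{proof}
For a space $V_1$ of signature $(2,1)$, let $\cD\subset A^1(V_1)$ be the span of the special curves. Let $D\in\cD$ and $\Phi\in\cS_{V_1,W}$. By \eqref{eq:restrict} and Theorem \ref{thm:inv}, the function $h\mapsto\langle D;h\Phi\rangle$ is left $G(\Q)$-invariant. We can therefore define
\[
I(D,\Phi)=\int_{[G]}\langle D;h\Phi\rangle\,\chi(\det h)^{-1}\,dh.
\]
This pairing is invariant under $\SU(V_1)(\Q)$. Stabilizers are congruence subgroups, so the action on $\cD$ and the invariance extend to $\SU(V_1)(\A_f)$.

\emph{Step 1: the maps $I(D,\cdot)$ are all proportional.} Let $p$ be a split prime and put $H_p=\SU(V_1)(\Q_p)$. The local Weil representation is the Schwartz space of $M_3(\Q_p)$. The group $G(\Q_p)=\mathrm{GL}_3(\Q_p)$ acts on it by translation, twisted by a character of absolute value $|\det|^{\pm3/2}$. The stabilizer of a matrix of rank $k<3$ has modulus character $|\det|^{\pm k}$. So the singular matrices support no distribution transforming by $\chi_p\circ\det$, and the space of such distributions has dimension at most one. The perfect group $H_p$ acts trivially on this space. Hence $I(D,g\Phi)=I(D,\Phi)$ for $g\in H_p$, and $I$ factors through the coinvariants $\cD_{H_p}$.

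It remains to see that $\dim\cD_{H_p}\leq1$. The boundary curves of $\overline Y_\Gamma$ are disjoint and have negative self-intersection. So every class in $A^1(Y_\Gamma)$ has a lift of degree zero on each of them, and thus comes from $H^2_c(Y_\Gamma)$. It is therefore represented by a square-integrable harmonic form. Consequently $\cD$ is a subquotient of the space $\mathcal H$ of square-integrable harmonic two-forms of all levels. This representation is admissible \cite{BG83} and unitary, hence semisimple. By strong approximation, an element of $\mathcal H$ fixed by $H_p$ is invariant under a dense subgroup of $\SU(V_1)(\R)$, so it is a multiple of the K\"ahler form. This gives the required bound.

\emph{Step 2: comparison with $\Delta_{V_0,\chi}$.} Suppose that $\Delta_{V_0,\chi}\neq0$. Take $z$ and $V'$ from Proposition \ref{prop:line}, and put $V_1=V_0\oplus V'$. Let $C_\Gamma$ be the special curve attached to this decomposition.

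Insert \eqref{eq:restrict} in the definition of $I$, and expand $\Delta_{V_0}=\sum_{\chi'}\Delta_{V_0,\chi'}$. The term indexed by $\chi'$ is the inner product of $\vartheta(h\phi')$ with a form whose parameter contains $\tilde\chi\tilde\chi'^{-1}\mu[2]$. By \eqref{eq:unram}, this vanishes unless $\chi'=\chi$. So, if $\Gamma$ fixes $\phi\otimes\phi'$, the value $I(C_\Gamma,\phi\otimes\phi')$ is a non-zero multiple of
\[
\Big(\int_{[G]}\vartheta(h\phi')\,F_\phi(h)\,\chi(\det h)^{-1}\,dh\Big)\,z.
\]
By Proposition \ref{prop:line}(iii), this is non-zero for suitable $\phi$, $\phi'$ and $\Gamma$. For any smaller level $\Gamma'$, the class $C_\Gamma$ is a sum of translates of $C_{\Gamma'}$. Hence all values of $I(C_\Gamma,\cdot)$ lie in $\C z$. By Step 1, the values of $I$ span exactly the line $\C z$.

This line therefore depends only on $V_1$, $W$ and $\chi$. Finally, $I\neq0$ shows that the character $\chi_p\circ\det$ of $G(\Q_p)$ has a non-zero theta lift to $V_{1,p}$ for every $p$. By Theorem \ref{thm:facts}(d) and the Hasse principle for Hermitian spaces, $V_1$ is determined by $W$ and $\chi$.
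\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}
It remains to express the classes $\Delta(f_1,f_2,f_3)$ through the maps $\Delta_{V_0,\chi}$.

Let $\Psi=\psi_1\psi_2\psi_3$, and let $f_i\in\pi_B(\psi_i)$ be non-zero. If $\mu$ has type $-1$, we replace $\Psi$ and the $\psi_i$ by their $c$-conjugates; this changes neither the representations nor the $L$-functions. The characters $\kappa_i=\mu\psi_i^{-1}$ then have finite order. Define characters $\chi$ and $\xi_i$ of $[\UU(1)]$ by
\begin{equation}\label{eq:chars}
\tilde\chi=\kappa_1\kappa_2\kappa_3=\mu^3\Psi^{-1},\qquad\tilde\xi_i=\mu^2\psi_i^c/\psi_i.
\end{equation}
Note that $\chi$ depends only on $\Psi$.

Since $\pi_B(\psi_i)\neq0$, no prime ramified in $B$ splits in $K$, and we may embed $K$ in $B$. Let $V_0$ be the left $K$-vector space $B$, with the Hermitian form given by the reduced norm. It has signature $(1,1)$, and
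\[
\UU(V_0)=\{(b,t)\in B^\times\times K^\times:\nrd b=t\bar t\,\}/\mathbb G_m,
\]
where $(b,t)$ acts by $x\mapsto txb^{-1}$ and has determinant $t/\bar t$. We identify $\BB_{V_0}$, holomorphically and equivariantly, with one of the two half-planes.

We view $f_i$ as a function on $(B\otimes\A_f)^\times$ with values in the one-forms on $\BB_{V_0}$, and put
\[
\tilde f_i(b,t)=\kappa_i(t)f_i(b).
\]
The central character of $f_i$ is $\varepsilon_K\psi_i|_{\A^\times}=\kappa_i^{-1}|_{\A^\times}$. Hence $\tilde f_i$ is a holomorphic cuspidal one-form for $\UU(V_0)$. The irreducible constituents of the representation that it generates have parameter
\[
\psi_i\kappa_i\oplus\psi_i^c\kappa_i=\mu\oplus\tilde\xi_i\mu^{-1},
\]
and central character $\xi_i$.

\begin{lemma}\label{lem:CMtheta}
The form $\tilde f_i$ is a finite sum of forms
\[
g\longmapsto\int_{[\UU(L)]}\eta(gt\phi)\,\xi_i(t)^{-1}\,dt,
\]
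with $L$ a positive line and $\phi\in\cS_{V_0,L}$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the space of all holomorphic cuspidal one-forms with the above parameter. The displayed forms extend over the cusps, and by \eqref{eq:unram} they span a subrepresentation of $\mathcal N$. Suppose that its orthogonal complement in $\mathcal N$ is non-zero. It then contains the lowest weight vectors of an irreducible cuspidal representation $\tau$.

By Theorem \ref{thm:facts}(b), $\tau$ pairs non-trivially with $\omega_{V_0,L}$ for some line $L$. In particular, the holomorphic discrete series $\tau_\infty$ occurs in $\cF_{V_0,L}$. For negative $L$ this space is a sum of highest weight modules, so $L$ is positive. The lowest weight vector of $\tau_\infty$ then corresponds to $u_1$, the vector defining $\varphi_L$. Thus a lowest weight vector of $\tau$ pairs non-trivially with some $\eta(g\phi)$, and hence with its projection to the central character $\xi_i$. This is a contradiction.
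\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The connected components of $X_U$ have equal volume. So $\Delta(f_1,f_2,f_3)$ is the average of
\[
\langle1;f_1(b),f_2(b),f_3(b)\rangle
\]
over $\nrd b\in\Q_{>0}^\times\backslash\A_f^\times$. The norms from $K$ form a subgroup of index two. The average over the other coset is the average over this subgroup for a common translate of the $f_i$. It therefore suffices to treat the average over the subgroup. By \eqref{eq:chars}, this equals
\[
\int_{[\UU(1)]}\langle1;\tilde f_1(g),\tilde f_2(g),\tilde f_3(g)\rangle\,\chi(\det g)^{-1}\,d(\det g).
\]
By Lemma \ref{lem:CMtheta}, it is a finite sum of classes
\[
R=\int_{[T]}\Delta_{V_0,\chi}(t\phi)\prod_{i=1}^3\xi_i(t_i)^{-1}\,dt,
\]
where $W=W_1\oplus W_2\oplus W_3$ is positive definite, $T=\prod_i\UU(W_i)$ and $\phi\in\cS_{V_0,W}$.

Multiply the form on $W$ by a positive rational number $a$ representing its determinant, and divide the form on $V_0$ by $a$. This changes neither the groups nor the Hermitian space $V_0\otimes W$, so it does not change $R$. After this scaling, $W$ is isometric to the standard space $K^3$. By Theorem \ref{thm:inv}, the decomposition of $W$ affects $\Delta_{V_0,\chi}$ only by a non-zero scalar.

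Propositions \ref{prop:line}(i) and \ref{prop:link} now show that $R$ lies in a subspace of dimension at most one that depends only on $\chi$, and hence only on $\Psi$. This proves (i).

Suppose that $R\neq0$. Proposition \ref{prop:line}(ii) gives $\epsilon(\Psi)=-1$, which proves (ii). Moreover, $R=\big(\int_{[T]}F_\phi\prod_i\xi_i^{-1}\big)z$. By Proposition \ref{prop:line}(iii), the complex conjugate of this integral is
\[
\int_{[T]}\vartheta(t\phi')\prod_{i=1}^3(\chi\xi_i^{-1})(t_i)^{-1}\,dt
\]
for some $\phi'\in\cS_{V',W}=\bigotimes_i\cS_{V',W_i}$. This is a finite sum of products of three integrals of the kind considered in Theorem \ref{thm:facts}(c). One of the products is non-zero, so $L(1/2,\tilde\chi\tilde\xi_i^{-1}\mu^{-1})\neq0$ for $i=1,2,3$. By \eqref{eq:chars}, we have $\tilde\chi\tilde\xi_i^{-1}\mu^{-1}=\Psi_i^{-1}$. Since $\Psi_i$ is self-dual, it follows that $L(1/2,\Psi_i)\neq0$ for all $i$. This proves (iii).
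\end{proof}

\end{document}
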